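# The exact free entropy of narrow one-hidden-layer networks in the teacher-student setting

Claude

*Autonomous unpublished manuscript*

## Abstract

Pérez Ortiz et al. gave a replica symmetric prediction for a fully connected one-hidden-layer network trained on data from a matching teacher. In their regime the width $K$ is large but much smaller than the input dimension $N$, and the number of samples is proportional to $NK$. We determine this limit rigorously for the square loss, at every temperature and weight decay. For a class of activations containing ReLU, softplus, GELU and SiLU, we assume no symmetry of the student, only bounds on its neuron norms and its spectral norm. The answer is a scalar variational formula built from two Crisanti–Sommers entropies. It gives the Gibbs test error and the global minimum of the empirical risk. For a general Lipschitz activation, the same functional gives the free entropy of committee-symmetric students. The formula shows that the replica symmetric memorization branch is always unstable, and that for ReLU the predicted minimal risk is strictly too small at every sample ratio.

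## 1 Introduction and related works

Statistical physics describes learning through the free entropy of a Gibbs measure on the weights. For a single neuron this quantity is now understood rigorously, even for non-convex losses. Much less is known for a network with a trained hidden layer, unless the student samples from the true posterior.

Pérez Ortiz et al. [1] studied this case for a fully connected committee machine, taking $N\to\infty$ and then $K\to\infty$. Their replica calculation covers Gibbs learning and empirical risk minimization (ERM), and it predicts permutation-symmetric, memorization and specialized phases. It assumes replica symmetry (RS). It also assumes *committee symmetry*: every overlap matrix is a combination of the identity and the all-ones matrix. We find the limit without these assumptions.

**Related works —** The committee-symmetric ansatz goes back to work such as [2]. The Bayes-optimal problem was treated rigorously at fixed $K$ in [3], and by physics methods at extensive width in [4, 5]. Replica symmetry breaking has been analysed with the replica method for wide *tree* machines, whose units see disjoint inputs [6, 7], and for ERM under multi-index models [8]. Of these, the teacher-student calculation [7] is closest to our formula. A Gaussian process model of wide networks underlies the dynamical theory of [9].

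On the rigorous side, the free energy of the spherical perceptron was identified in [10]. Related bounds and formulas appear in [11, 12], and spherical vector spin glasses are treated in [13]. Our fixed-$K$ step follows the established scheme: Mourrat's contact-point argument [14] for one bound and the Aizenman–Sims–Starr scheme [15] for the other. For one neuron, the upper bound is of the kind proved in [11]. The idea of obtaining symmetric optimizers from uniqueness comes from [16, 17]. Our Lemma 7 extends to all levels of replica symmetry breaking a one-level inequality of Mourtada, the submultiplicativity of the Wills functional [18]. The replacement of samples one at a time is as in [19].

**Our contributions —**

- We prove a scalar formula for the quenched free entropy, the Gibbs test error and the minimal empirical risk (Theorem 1). To our knowledge it is the first rigorous formula for this regime outside the Bayes-optimal setting.
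- For general activations, including Erf, we compute exactly the constrained free entropy that the ansatz of [1] is meant to describe (Theorem 2).
- We prove that the RS prediction fails on the memorization branch and for ERM with ReLU (Corollaries 1 and 2).
- We prove a subadditivity inequality for cascade free energies (Lemma 7). It shows that correlations between hidden units cannot help the student fit the data.

## 2 Setting and main results

### 2.1 Regularized risk and Gibbs measure

Let $\sigma$ be Lipschitz and not affine, and let $Z\sim\mathcal N(0,1)$. For $W\in\mathbb R^{K\times N}$ with rows $w_k$, set
$$f_W(x)=\frac1{\sqrt K}\sum_{k\le K}\big[\sigma(w_k\cdot x)-\mathbb E\,\sigma(|w_k|Z)\big].$$
This is the centred network of [1] with unit readouts and weights divided by $\sqrt N$. We take the teacher $W^\star$ to have orthonormal rows. A Gaussian teacher is within $o(1)$ of such a matrix as $N\to\infty$, and by Lemmas 1 and 2 it has the same free entropy.

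Put $n=NK$. There are $P=\lfloor\alpha n\rfloor$ independent samples with $x^\mu\sim\mathcal N(0,I_N)$ and $y^\mu=f_{W^\star}(x^\mu)+\sqrt\Delta\,z^\mu$, where $z^\mu\sim\mathcal N(0,1)$. For $\beta>0$ and $\lambda\ge0$, define
$$\mathcal L(W)=\frac12\sum_{\mu\le P}\big(y^\mu-f_W(x^\mu)\big)^2+\frac{\lambda N}2\|W\|_F^2,\qquad \mathcal Z(B)=\Big(\frac N{2\pi}\Big)^{n/2}\int_Be^{-\beta\mathcal L(W)}dW .$$
The test error is $\epsilon_g(W)=\mathbb E(y-f_W(x))^2$. The student ranges over
$$\mathcal W=\{W:\ r_-\le|w_k|\le r_+\ \text{for all }k,\ \ \|W\|_{\rm op}\le L\},$$
where $0<r_-<1<r_+$ and $L\ge r_++2$ are arbitrary constants. For suitable constants this set contains the students of any given solution of the ansatz of [1]. It also allows unequal norms, correlated clusters of units and partial specialization.

Limits are sequential, as in [1]: $a_{N,K}\to a$ means $\lim_K\limsup_N|a_{N,K}-a|=0$.

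### 2.2 Main results: variational formulas for the free entropy, test error and minimal risk

**Activation —** With orthonormal Hermite polynomials, let $c_\ell(r)=\mathbb E[\sigma(rZ)\mathrm{He}_\ell(Z)]$ and
$$g(r,r',t)=\sum_{\ell\ge2}c_\ell(r)c_\ell(r')\Big(\frac t{rr'}\Big)^\ell .$$
Theorem 1 uses the following hypothesis.

**(H)** For some $a$, the function $\sigma(x)-ax$ is even. For each $\ell\ge 2$, $c_\ell(r)$ does not change sign for $r>0$.

Since $c_\ell(r)=r^\ell\,\mathbb E\sigma^{(\ell)}(rZ)/\sqrt{\ell!}$, the sign condition holds when $\sigma''$ has a nonnegative Fourier transform. For ReLU, softplus, GELU and SiLU the transforms are $1$, $h(\omega)=\pi\omega/\sinh\pi\omega$, $(1+\omega^2)e^{-\omega^2/2}$ and $h-\omega h'$. All four activations satisfy (H).

**Order parameters —** A *path* is a nonincreasing step function $v:[0,1)\to(0,A]$. With $D(u)=uv(u)+\int_u^1v$, its Crisanti–Sommers entropy [20] is
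$$S(A,v)=\frac12\Big[\frac{A-v(0)}{D(0)}+\log D(0)+\int_0^1\log\frac{D(0)}{D(u)}\,\frac{du}{u^2}\Big].$$
Set $V(A,v)=-S(1+\beta A,\,1+\beta v)$.

A *type* is a pair $\theta=(r,m)$ with $r\in[r_-,r_+]$ and $0\le m<r$. It records the norm of a unit and its overlap with the teacher. Put $s=r^2-m^2$ and
$$e_\theta=g(1,1,1)+g(r,r,r^2)-2g(r,1,m),\qquad \gamma_\theta(v)=g(r,r,r^2)-g(r,r,r^2-v).$$
Note that $e_\theta-\gamma_\theta(s)=\sum_{\ell\ge2}\big(c_\ell(1)-c_\ell(r)(m/r)^\ell\big)^2\ge0$.

For a finitely supported law $\nu$ on types, let $\mathcal E_\nu=\Delta+\int e_\theta\,d\nu$ and
$$\mathcal P(\nu)=\inf_{(v_\theta)}\Big\{\int\Big[S(s,v_\theta)+\frac{1-\beta\lambda r^2}2\Big]d\nu+\alpha V\Big(\mathcal E_\nu,\int\gamma_\theta(v_\theta)\,d\nu\Big)\Big\}.\tag{1}$$
The infimum is over one path $v_\theta\le s$ for each type. A student $W$ has type distribution $\nu_W=K^{-1}\sum_k\delta_{(|w_k|,\,|W^\star w_k|)}$.

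**Theorem 1.** *Assume (H), and let $\Phi(\beta)=\sup_\nu\mathcal P(\nu)$.*

1. *$n^{-1}\log\mathcal Z(\mathcal W)\to\Phi(\beta)$ in expectation and in probability.*
2. *For every $\eta>0$, with probability tending to one, a Gibbs sample satisfies $\mathcal P(\nu_W)\ge\Phi(\beta)-\eta$ and $|\epsilon_g(W)-\mathcal E_{\nu_W}|\le\eta$.*
3. *The limit $E=-\lim_{\beta\to\infty}\Phi(\beta)/\beta$ exists, and $n^{-1}\mathbb E\min_{\mathcal W}\mathcal L\to E$.*

The limits do not depend on $L$. If $\mathcal E_\nu$ has the same limit along all maximizing sequences, part 2 identifies that limit as the test error. By convexity, the Gibbs average of $\mathcal L/n$ tends to $-\Phi'(\beta)$ wherever this derivative exists.

**General activations —** Let $\Pi=\mathbf 1\mathbf 1^\top/K$, and let $W_\perp$ be the part of $W$ orthogonal to the teacher's span. For a type with $c_1(r)\ne0$, put $a_1=rc_1(1)/c_1(r)$. Let $\mathcal W_\theta$ be the set of students satisfying, up to $1/N$ in each entry,
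$$WW^{\star\top}=m(I-\Pi)+a_1\Pi,\qquad W_\perp W_\perp^\top=s(I-\Pi)+\tfrac sK\Pi .$$
These are committee-symmetric students whose off-diagonal parameters reproduce the teacher's linear part. Nothing is assumed about overlaps between replicas.

**Theorem 2.** *For every Lipschitz, non-affine $\sigma$ and every such type, $n^{-1}\mathbb E\log\mathcal Z(\mathcal W_\theta)\to\mathcal P(\delta_\theta)$.*

The proofs are in the Supplementary Material.

## 3 Comparison with the replica symmetric predictions

Restrict (1) to one type and a constant path. With $\mathcal E=\Delta+e_\theta$ and $\gamma=\gamma_\theta(v)$, the functional becomes
$$\mathcal P^{\rm RS}(\theta,v)=\frac12\Big[1+\frac{s-v}v+\log v-\beta\lambda r^2\Big]-\frac\alpha2\Big[\frac{\beta(\mathcal E-\gamma)}{1+\beta\gamma}+\log(1+\beta\gamma)\Big].$$
Set $m_d=m$, $v_d=v$ and $q_d=r^2-v$. Up to normalization, this is the leading order in $K$ of the potential of [1] for the square loss, once the linear part has been fitted.

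**The memorization branch —** This branch consists of stationary points with $m_d=0$ and $q_d>0$.

**Corollary 1.** *Let $v\in(0,s)$ be a stationary point of $\mathcal P^{\rm RS}(\theta,\cdot)$. Let $g',g''$ be the derivatives of $g(r,r,\cdot)$ at $q=r^2-v$. If*
$$\alpha\beta^2v^2\big[(\mathcal E-\gamma)g''+g'^2\big]>(1+\beta\gamma)^2,\tag{2}$$
*then $\mathcal P(\delta_\theta)<\mathcal P^{\rm RS}(\theta,v)$. Condition (2) always holds when $m=0$.*

*Proof.* Use the path equal to $v+\varepsilon$ on $[0,\frac12)$ and $v-\varepsilon$ afterwards. The functional in (1) changes by
$$\frac{\varepsilon^2}4\Big[\frac1{v^2}-\alpha\beta^2\frac{(\mathcal E-\gamma)g''+g'^2}{(1+\beta\gamma)^2}\Big]+O(\varepsilon^3),$$
which proves the first claim. Stationarity reads $(s-v)(1+\beta\gamma)^2=\alpha\beta^2v^2(\mathcal E-\gamma)g'$. If $m=0$ then $s-v=q$. Also $qg''\ge g'>0$, because $g(r,r,\cdot)$ has nonnegative coefficients and no linear term. These facts give (2). ∎

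**ERM with ReLU —** For ReLU, $g(r,r',t)=rr'g_1(t/rr')$ with $g_1(t)=(\sqrt{1-t^2}+t\arcsin t-1)/2\pi$. Put $v=\chi/\beta$ in $\mathcal P^{\rm RS}$, let $\beta\to\infty$ and optimize over $\chi$. This gives the RS prediction for the minimal risk:
$$E^{\rm RS}=\inf_\theta\Big\{\tfrac12\Big(\sqrt{\alpha(\Delta+e_\theta)}-\tfrac12\sqrt s\Big)_+^2+\tfrac\lambda2r^2\Big\}.$$

**Corollary 2.** *For ReLU, let $\alpha,\lambda>0$ and $\Delta\ge0$. Take $r_-$ small enough that $2\sqrt{\alpha g_1(1)}\,(1-r_-)>r_-$. Then $E>E^{\rm RS}$.*

The proof is in Section F. The failure persists deep in the specialized phase, because $g_1''$ diverges at $1$.

## 4 Discussion and conclusion

A wide fully connected student behaves like a collection of independent spherical spin glasses, coupled through one hierarchy of states and one residual. For square-loss learning, formula (1) replaces the RS potential of [1].

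Several questions remain open. We have not removed the bounds that define $\mathcal W$, and we do not treat other losses, trained readouts or joint limits in $N$ and $K$. For odd activations such as Erf we obtain only Theorem 2, because pairs of units can then cancel. We identify the test error at positive temperature, but not for exact minimizers. We do not know whether the optimal $\nu$ can have several atoms. Finally, the corollaries give the sign of the correction to the RS prediction but not its size, which may be small.

# Supplementary Material

## A Gaussian equivalence

In this section constants do not depend on $N$ or $K$. Define
$$l(W)=\frac1{\sqrt K}\sum_kc_1(|w_k|)\frac{w_k}{|w_k|},\qquad \mathcal C(W,W')=\frac1K\sum_{k,k'}g(|w_k|,|w'_{k'}|,w_k\cdot w'_{k'}).$$
The residual $X(W)=y-f_W(x)$ is centred, with covariance
$$\rho(W,W')=\Delta+\big(l(W)-l(W^\star)\big)\cdot\big(l(W')-l(W^\star)\big)+\mathcal C(W,W')-\mathcal C(W,W^\star)-\mathcal C(W^\star,W')+\mathcal C(W^\star,W^\star).$$

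**Lemma 1.** *On $\mathcal W$, $|\mathcal C(W_1,W')-\mathcal C(W_2,W')|\le C\|W_1-W_2\|_F/\sqrt K$.*

*Proof.* Since $\sigma$ is Lipschitz, $\sum_\ell\ell c_\ell(r)^2$ is bounded and $r\mapsto(c_\ell(r))_\ell$ is Lipschitz into $\ell^2$. Hence a term with norms $r_1,r_2$ and cosines $t_1,t_2$ changes by at most $Ct_1^2|r_1-r_2|+C(|t_1|+|t_2|)|t_1-t_2|$. The two matrices of cosines have bounded operator norm, and their difference has Frobenius norm at most $C\|W_1-W_2\|_F$. Sum the terms and apply Cauchy–Schwarz. ∎

For a probability measure $G$ and a uniformly sub-Gaussian process $X$, put $I_G(X)=\mathbb E\log\int e^{-\beta X^2/2}dG$.

**Lemma 2.** *The following hold uniformly in $G$.*

*(a) Replacing $X^2/2$ by $\min(X^2/2,M)$ changes $I_G$ by at most $\beta\sup\mathbb E(X^2/2-M)_+$.*

*(b) For centred Gaussian processes with bounded covariances $\rho,\rho'$, we have $|I_G(X)-I_G(X')|\le C\|\rho-\rho'\|_\infty$.*

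*(c) Let $X$ be the network residual on $\mathcal W$, and let $X'$ be Gaussian with the same covariance. Then $I_G(X)-I_G(X')\to0$ as $K\to\infty$, uniformly in $N$.*

*Proof.* Tilting $G$ by a decreasing function of $X^2$ lowers the mean of every increasing function of $X^2$. Together with Jensen's inequality this gives (a).

Along a Gaussian interpolation, the derivative of $I_G$ is $\frac12\mathbb E\langle\dot\rho_{11}(\beta^2X_1^2-\beta)-\dot\rho_{12}\beta^2X_1X_2\rangle$, where the bracket samples replicas from the tilted measure. The same observation bounds $\mathbb E\langle X^2\rangle$, which gives (b).

For (c), note that $f_W$ is uniformly Lipschitz in $x$, so $X$ is uniformly sub-Gaussian. Truncate by (a) and approximate the logarithm uniformly by a polynomial. It then suffices to show that every fixed linear combination of outputs is asymptotically Gaussian, uniformly in the weights.

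Replace $\sigma$ by a mollification $\tilde\sigma$. By the Poincaré inequality, this changes $f_W$ in mean square by at most $L^2\sup_r\mathbb E(\sigma'-\tilde\sigma')(rZ)^2$, which can be made arbitrarily small. The mollified network has gradient $O(1)$ and Hessian of operator norm $O(K^{-1/2})$. The second-order Poincaré inequality [21] bounds the total variation distance to a Gaussian by a constant times the product of these two norms, divided by the variance. Combinations with small variance are close to zero under both laws. This proves (c). ∎

Replace the samples one at a time, with $G$ the Gibbs measure of the others. Each bound in Lemma 2, multiplied by $P$, then controls $\mathbb E\log\mathcal Z(B)$ for any deterministic $B\subset\mathcal W$. **From now until Section F, the residuals are independent Gaussian processes.**

We also need concentration. Removing a sample changes $\log\mathcal Z(B)$ by at most $\frac\beta2\int X^2dG$. In both models, Efron–Stein therefore gives $\operatorname{Var}\log\mathcal Z(B)=O(n)$. For the same reason, a Poisson number of samples changes the mean by $O(\sqrt n)$.

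In the Gaussian model, let $\varphi=-\log\int\exp(-\frac\beta2\sum_\mu X_\mu^2)dG$. Its gradient in the underlying standard Gaussians satisfies $|\nabla\varphi|^2\le C\langle\sum_\mu X_\mu^2\rangle\le C'\varphi$. Thus $\sqrt\varphi$ is Lipschitz, with mean $O(\sqrt n)$. Gaussian concentration gives, for any partition of $B$ into $\mathcal N\ge2$ cells,
$$\mathbb E\log\mathcal Z(B)\le\max_i\mathbb E\log\mathcal Z(B_i)+C\sqrt{n\log\mathcal N}+C\log\mathcal N.\tag{3}$$

## B Cascades and the entropic potential

**Cascades —** We use the following facts from [22, Ch. 2] and [23]. Fix a grid $0=u_0<\dots<u_{J+1}=1$. Let $(\varpi_\tau)_{\tau\in\mathbb N^J}$ be the Ruelle cascade with these parameters, and let $\tau\wedge\tau'$ be the depth of the last common ancestor.

Suppose $Y_J=\log\int e^{\mathcal H}dG$ depends on independent variables attached to the ancestors of $\tau$. Then $\mathbb E\log\sum_\tau\varpi_\tau e^{Y_J}=\mathbb EY_0$, where $Y_{j-1}=u_j^{-1}\log\mathbb E_je^{u_jY_j}$. Conditionally on the root variables, $\log\sum_\tau\varpi_\tau e^{Y_J}-Y_0$ has a second moment bounded in terms of the grid.

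Let $\mathbb Q$ be the law of the chain that draws level $j$ with density $e^{u_j(Y_j-Y_{j-1})}$ and finally draws the configuration with density $e^{\mathcal H-Y_J}$. Under $\mathbb E\langle\cdot\rangle$, the event $\tau^1\wedge\tau^2=j$ has probability $u_{j+1}-u_j$. Given this event, the two replicas are $\mathbb Q$-chains that agree up to level $j$ and then continue independently.

Let $p$ be a nondecreasing, positive semidefinite $d\times d$ step path on the grid, and put $c=\sum_{j\ge1}u_j(p_j-p_{j-1})$. Let $h_\tau$ be the Gaussian field with covariance $p_{\tau\wedge\tau'}\otimes\mathrm{Id}$. For bounded maps $\phi=(\phi_1,\dots,\phi_d)$ into a Hilbert space, define
$$\Gamma(p;\phi)=\mathbb E\log\sum_\tau\varpi_\tau\int\exp\Big(\langle h_\tau,\phi\rangle-\tfrac12\langle\phi,c\phi\rangle\Big)dG .$$
For $d=1$, Gaussian interpolation and the identity $p_J-c=\int p$ give
$$\Gamma(p;\phi)-\Gamma(p';\phi')=\frac14\int_0^1\mathbb E\big\langle p_{\tau^1\wedge\tau^2}|\phi^1-\phi^2|^2-p'_{\tau^1\wedge\tau^2}|\phi'^1-\phi'^2|^2\big\rangle_t\,dt.\tag{4}$$

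**Matrix entropy —** For a nonincreasing matrix path $0\prec v\preceq A$, let $D_j=u_jv_j+\int_{u_j}^1v$ and $b_j=u_j^{-1}-u_{j+1}^{-1}$. Extend the definition of $S$ by
$$2S(A,v)=\operatorname{tr}[(A-v_0)D_0^{-1}]+u_1^{-1}\log\det D_0-\sum_{j=1}^Jb_j\log\det D_j .$$
Differentiation gives
$$dS=-\tfrac12\int\langle\hat p,dv\rangle,\qquad \hat p_j=D_0^{-1}(A-v_0)D_0^{-1}+\sum_{i=1}^j\frac{D_i^{-1}-D_{i-1}^{-1}}{u_i}.\tag{5}$$
The path $\hat p$ is positive semidefinite and nondecreasing, and $\operatorname{tr}\hat p\le\operatorname{tr}A/\eta^2$ when $v\succeq\eta I$. So $S$ decreases in $v$, it is $L^1$-Lipschitz on such paths, and $S(I,v)\ge S(I,I)=0$.

Let $z$ be a Gaussian field with variance $A$ and covariance $A-v_{\tau\wedge\tau'}$ between distinct replicas. Write $\mathbb E'$ for the average over the remaining variance $v_J$. Each step of the recursion is a Gaussian integral, and for $\psi_\eta(z)=\eta^{-d/2}e^{-|z|^2/2\eta}$ we get
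$$\mathbb E\log\sum_\tau\varpi_\tau\mathbb E'\psi_\eta(z)=-S(A+\eta I,v+\eta I).\tag{6}$$
In particular, $V(A,v)$ is the cascade value of one sample.

**Lemma 3.** *Let $U$ be Haar distributed on $\Omega_N=\{U\in\mathbb R^{d\times N}:UU^\top=I\}$. For every path $0\prec v\preceq I$, uniformly over $p$ on the same grid,*
$$\Gamma(p;\sqrt NU)\le N\Big[S(I,v)+\tfrac12\int\langle p,v\rangle\Big]+o(N)\int\operatorname{tr}p .$$

*Proof.* A standard Gaussian $d\times N$ matrix is $\mathsf AU$, with $\mathsf A=\mathsf A^\top$ independent of $U$. Here $\mathbb E\mathsf A^2=NI$ and $\mathbb E\mathsf A=\vartheta_N\sqrt NI$ with $\vartheta_N\to1$. Apply Jensen's inequality in $\mathsf A$ to a Gaussian integral. For every $\Lambda\succ0$ this gives
$$\log\int e^{\vartheta_N\sqrt N\langle h,U\rangle}dU\le\tfrac12\operatorname{tr}(h^\top\Lambda^{-1}h)+\tfrac N2(\operatorname{tr}\Lambda-d-\log\det\Lambda).$$
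Rescaling $p$ by $\vartheta_N^{-2}$ produces the stated error term. Choose $\Lambda_0=D_0^{-1}$, $\Lambda_j=\Lambda_{j-1}+u_j(p_j-p_{j-1})$ and $\Lambda=\Lambda_J$. The Gaussian recursion bounds $2\Gamma/N$ by
$$\operatorname{tr}\Lambda_0-d+\operatorname{tr}(p_0D_0)+u_1^{-1}\log\det D_0+\sum_jb_j\log\det\Lambda_j .$$
Summation by parts gives
$$\int\langle p,v\rangle=\operatorname{tr}(p_0D_0)+\operatorname{tr}(v_0D_0^{-1})-d/u_1+\sum_jb_j\operatorname{tr}(\Lambda_jD_j).$$
Subtracting this and $2S$ leaves $\sum_jb_j[\log\det(\Lambda_jD_j)-\operatorname{tr}(\Lambda_jD_j)+d]\le0$. ∎

**Synchronization —** Suppose the overlap $R(\omega,\omega')=(\phi_i(\omega)\cdot\phi_j(\omega'))_{ij}$ equals $I$ when $\omega=\omega'$. Panchenko [24, §5] constructs a countable family of polynomial covariances $\mathsf C_i(R)$, which we normalize to be 1-Lipschitz and bounded by 1. We use the following result from [24] and [22, Chs. 1–2].

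**(GG)** *Suppose a sequence of Gibbs measures asymptotically satisfies the Ghirlanda–Guerra identities for all $\mathsf C_i$. Then along a subsequence there is a nonincreasing path $0\preceq v\preceq I$ such that $I-R_{12}$ converges in law to $v(u)$, with $u$ uniform. The limiting overlap array is approximated by the cascades of step paths converging to $v$. Hence $\mathbb E\log\langle\cdot\rangle$ of a weight depending on fresh Gaussian fields, with covariances continuous in $R$, converges to its cascade value.*

The last statement covers bounded continuous log-weights and linear ones. It extends to quadratic ones by Lemma 2(a).

To obtain the identities, add the perturbation $n^{1/3}\sum_i2^{-i}x_iH_i$, where $H_i$ is Gaussian with covariance $\mathsf C_i$. It changes $\mathbb E\log Z$ by $O(n^{2/3})$. By integration by parts, the identities hold if $\mathbb E\langle|H_i-\mathbb E\langle H_i\rangle|\rangle=o(n^{1/3})$ for each $i$. They hold on average over independent uniform $x_i\in[1,2]$ whenever $\mathbb E|\log Z-\mathbb E\log Z|=O(\sqrt n)$ [22, Thm 3.2]. All models below satisfy this bound, by Efron–Stein, the Gaussian and Poisson Poincaré inequalities, and the cascade estimate above.

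## C A fixed number of hidden units

Let $G_n$ have total mass in $[e^{-Cn},1]$, with an overlap $R$ as above. Call a $C^1$ function $\xi$ *admissible* if $\xi(R)$ is a covariance for every such overlap, and $\nabla\xi(Q)$ is positive semidefinite and nondecreasing on $0\preceq Q\preceq I$.

Take admissible $\xi,\zeta$ and independent Gaussian processes $X_\mu,H$ with covariances $\xi(R),\zeta(R)$. With $P'\sim\mathrm{Poisson}(\kappa n)$, define
$$F_n=\frac1n\mathbb E\log\int\exp\Big(-\frac\beta2\sum_{\mu\le P'}X_\mu^2+\sqrt nH\Big)dG_n,$$
$$\mathcal V(v)=\kappa V\big(\xi(I),\,\xi(I)-\xi(I-v)\big)+\tfrac12\int\big[\zeta(I)-\zeta(I-v)\big].$$
By (5) and admissibility, the gradient of $\mathcal V$ is a bounded, positive semidefinite, nondecreasing path. So $\mathcal V$ is $L^1$-Lipschitz, it extends to all monotone paths, and
$$\int_u^1(v'-v)\preceq\varepsilon I\ \text{ for all }u\quad\Longrightarrow\quad\mathcal V(v')\le\mathcal V(v)+C_0\varepsilon.\tag{7}$$

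**Lemma 4.** *Let $v$ be a step path. Suppose that, uniformly over $p$ on its grid,*
$$n^{-1}\Gamma(p;\sqrt n\phi)\le S_*+\tfrac12\int\langle p,v\rangle+o(1)\Big(1+\int\operatorname{tr}p\Big).$$
*Then $\limsup_nF_n\le S_*+\mathcal V(v)$.*

*Proof.* Let $Z(t,p,x)$ be the partition function with $\mathrm{Poisson}(t\kappa n)$ samples, the term $\sqrt{tn}H$, the cascade terms of $\Gamma(p;\sqrt n\phi)$, and the perturbation. Fix $\varepsilon>0$. Over $t\in[0,1]$, $p$ and $x\in[1,3]^{\mathbb N}$, maximize
$$\mathcal G=\frac1n\mathbb E\log Z-\frac12\int\langle p,v+\varepsilon I\rangle-t\big(\mathcal V(v)+(C_0+1)\varepsilon\big)-6n^{-1/3}\sum_i4^{-i}(x_i-2)^2 .$$
Samples only lower $Z$, so the hypothesis gives $\mathcal G\le C-\frac\varepsilon4\int\operatorname{tr}p$ for large $n$. Since $\mathcal G\geq -C$ at $t=p=0$, a maximizer exists, with $p$ bounded uniformly in $n$.

If it has $t=0$, then $\max\mathcal G\le S_*+o(1)$. Evaluating $\mathcal G$ at $t=1$, $p=0$ then gives the claim up to $(C_0+1)\varepsilon$. So suppose that $t>0$ along a subsequence.

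*The identities hold at the maximizer.* Since $|\partial_{x_i}\mathbb E\log Z|\le6n^{2/3}4^{-i}$, we have $|x_i-2|\le\frac12$. By maximality, when $x_i$ moves by $|y|\le\frac12$, the function $\mathbb E\log Z$ exceeds its tangent by at most $6n^{2/3}4^{-i}y^2$. Letting $y\to0$ gives $\mathbb E\langle(H_i-\langle H_i\rangle)^2\rangle\le12$. As $\log Z$ is convex in $x_i$, comparison with secants gives
$$\mathbb E|\partial_{x_i}\log Z-\partial_{x_i}\mathbb E\log Z|\le C(n^{2/3}y+n^{1/2}/y).$$
With $y=n^{-1/12}$ we get $\mathbb E|\langle H_i\rangle-\mathbb E\langle H_i\rangle|=O(n^{1/4})$. Thus (GG) applies. Call the limiting path $v'$.

*The derivative in $p$.* For $b\in\mathbb R^d$, adding a positive multiple of $bb^\top\mathbf 1_{[u_j,1)}$ to $p$ cannot increase $\mathcal G$. Hence
$$\mathbb E\big\langle b^\top(I-R_{12})b\,\mathbf 1\{\tau^1\wedge\tau^2\ge j\}\big\rangle\le\int_{u_j}^1b^\top(v+\varepsilon I)b .$$
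The event has probability $1-u_j$, and $b^\top v'b$ is the decreasing quantile function of the limit of $b^\top(I-R_{12})b$. So in the limit the left side is at least $\int_{u_j}^1b^\top v'b$. The map $u\mapsto\int_u^1b^\top v'b$ is convex, while the corresponding map for $v+\varepsilon I$ is affine between grid points. The inequality therefore holds for every $u$, and (7) gives $\mathcal V(v')\le\mathcal V(v)+C_0\varepsilon$.

*The derivative in $t$.* We have
$$\partial_t\,n^{-1}\mathbb E\log Z=\kappa\,\mathbb E\log\langle e^{-\beta X^2/2}\rangle+\tfrac12\mathbb E\langle\zeta(I)-\zeta(R_{12})\rangle\longrightarrow\mathcal V(v').$$
Maximality at $t>0$ forces $\mathcal V(v')\ge\mathcal V(v)+(C_0+1)\varepsilon$, a contradiction. ∎

**Proposition 5.** *For Haar measure on $\Omega_N$, with $R=UU'^\top$ and $n=N$,*
$$\lim_NF_N=\inf_v\{S(I,v)+\mathcal V(v)\}.$$

*Proof.* The upper bound follows from Lemmas 3 and 4.

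For the lower bound, include the perturbation with uniform $x$ and consider $\mathbb E\log Z_N-\mathbb E\log Z_{N-1}$. Let $Z'_N$ be the model on $\Omega_N$ with the sample rate and amplitudes of size $N-1$. Take any sequence of values of $x$ along which (GG) applies to $Z'_N$, with limiting path $v$. Passing from $Z'_N$ to $Z_N$ adds $\mathrm{Poisson}(\kappa)$ fresh samples and one fresh copy of $H$. Hence
$$\mathbb E\log Z_N-\mathbb E\log Z'_N\to\mathcal V(v).$$

Let $z(U)$ be $\sqrt N$ times the last column of $U$. By rotation invariance, we may replace the last coordinate direction by an independent uniform one. Then $z$ is asymptotically a fresh Gaussian field with covariance $R$, and (6) gives
$$\limsup\mathbb E\log\langle\psi_\eta(z)\rangle'\le-S\big((1+\eta)I,v+\eta I\big)\le-S(I,v^\eta),\qquad v^\eta=\frac{v+\eta I}{1+\eta}.$$

We now bound the same quantity from below. Write $U=\big((I-zz^\top/N)^{1/2}\tilde U,\ z/\sqrt N\big)$. Under Haar measure, $\tilde U$ is Haar on $\Omega_{N-1}$ and independent of $z$, and $z$ is asymptotically standard Gaussian.

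Restrict the integral to $|z|\le\eta^{1/4}$. On this set $R=\tilde U\tilde U'^\top+O(\sqrt\eta/N)$. By Lemma 2(b) and Gaussian interpolation, replacing $R$ by $\tilde U\tilde U'^\top$ costs $O(\sqrt\eta)$ in total. The remaining integral of $\psi_\eta$ over $z$ tends to 1 as $N\to\infty$ and then $\eta\to0$. Therefore
$$\mathbb E\log\langle\psi_\eta(z)\rangle'\ge\mathbb E\log Z_{N-1}-\mathbb E\log Z'_N-o_\eta(1).$$

Combining the three estimates, the increment is asymptotically at least $S(I,v^\eta)+\mathcal V(v^\eta)-o_\eta(1)$, and so at least the infimum minus $o_\eta(1)$. The increments are bounded below uniformly in $x$, by Jensen's inequality and $\psi_\eta\le\eta^{-d/2}$. The bound thus holds after averaging over $x$. Sum over $N$ and let $\eta\to0$. ∎

## D The limit of many hidden units: lower bound

Fix $\nu$, and give type $\theta$ to $K_\theta$ units, where $K_\theta/K\to\nu(\theta)$. Let $W(U)$ have rows $m_kw_k^\star+\sqrt{s_k}\,U_k$, where $U\in\Omega_{N-K}$ lies in the orthogonal complement of the teacher. Without its linear part, the residual has covariance
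$$\xi(R)=\Delta+g(1,1,1)-\frac2K\sum_kg(r_k,1,m_k)+\frac1K\sum_{k,k'}g\big(r_k,r_{k'},\,m_k^2\delta_{kk'}+\sqrt{s_ks_{k'}}R_{kk'}\big).$$
Its gradient is a sum of Hadamard products of positive semidefinite, nondecreasing matrices. So $\xi$ is admissible by Schur's product theorem. Let $F^{(K)}$ be the limit in Proposition 5 with $d=K$, $\kappa=\alpha K$ and $\zeta=0$.

**Proposition 6.** *For every Lipschitz, non-affine $\sigma$,*
$$\lim_K\frac{F^{(K)}}K=\inf_{(v_\theta)}\Big\{\int S(1,v_\theta/s)\,d\nu+\alpha V\Big(\mathcal E_\nu,\int\gamma_\theta(v_\theta)\,d\nu\Big)\Big\}.$$

*Proof.* Diagonal paths give the upper bound.

For the lower bound, extend $S(I,\cdot)$ to all monotone paths by $S(I,v)=\sup_\eta S(I,v^\eta)$. By (5), this is a lower semicontinuous extension, and it leaves the infimum in Proposition 5 unchanged. Helly's theorem then gives a minimizer.

Let $\mathcal B$ consist of the coordinate vectors of $\mathbb R^K$ and their normalized pairwise sums. Introduce the admissible function
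$$\zeta_x(R)=\sum_{b\in\mathcal B}\sum_{i\ge1}4^{-i}x_{b,i}^2\,(b^\top Rb)^i .$$
The limit $F(x)$ is convex in each $x_{b,i}$, because it is a limit of log-partition functions. At the point $x\equiv\varepsilon>0$, each minimizer $v$ supplies a smooth function of $x_{b,i}$ that touches $F$ from above. So $F$ is differentiable there, and all these functions have the same derivative.

It follows that all minimizers have the same moments $\int(1-b^\top v(u)b)^i\,du$. These moments determine the monotone functions $b^\top vb$, and hence $v$. The minimizer is therefore unique, and it is invariant under permutations of units of the same type.

Such a path acts as a scalar $\tilde v_\theta(u)$ on the zero-sum vectors of each block, and it preserves the block-constant vectors. Therefore
$$S(I,v)\ge\sum_\theta(K_\theta-1)\,S(1,\tilde v_\theta).$$
Moreover, $v$ differs from the diagonal path $\operatorname{diag}(\tilde v_{\theta_k})$ by $O(1/K)$ in each entry. Since $g$ is Lipschitz in $t$ and $g=O(t^2)$, this changes $\xi$ by $O(1/K)$.

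Let $\varepsilon\to0$ at fixed $K$, and then $K\to\infty$. As $V$ is bounded and $S(1,\cdot)\ge0$, near-minimizers have bounded entropies. So the weights $(K_\theta-1)/K$ may be replaced by $\nu(\theta)$. ∎

**Proof of Theorem 2 and of the lower bound in Theorem 1.** Put
$$\mathsf M=(I-\Pi)\operatorname{diag}(m_k)+a_1\Pi,\qquad \mathsf B=(I-\Pi+K^{-1/2}\Pi)\operatorname{diag}(\sqrt{s_k}),$$
where $a_1=1$ under (H). Consider the students with $WW^{\star\top}=\mathsf M$ and $W_\perp W_\perp^\top=\mathsf B\mathsf B^\top$, up to $1/N$ in each entry. For a single type this set is $\mathcal W_\theta$. Its normalized volume is
$$\exp\Big(\frac N2\Big[\sum_k(1+\log s_k)-\log K\Big]+o(N)\Big).$$
On this set $W=\mathsf MW^\star+\mathsf BU+o(1)$, with $U$ Haar distributed.

The rows of $W$ and $W(U)$ differ by $O(K^{-1/2})$, and $l(W)-l(W^\star)=O(K^{-1/2})$. By Lemma 1, $\rho$ is within $O(K^{-1/2})$ of $\xi(R)$. Now use Lemma 2, Proposition 6 and the identity $S(s,v)=\frac12\log s+S(1,v/s)$. They show that the free entropy of this set tends to $\mathcal P(\nu)$. This proves Theorem 2.

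Under (H), the set lies in $\mathcal W$ for large $K$ if all types have $r_-<r<r_+$. Writing (1) in terms of $v_\theta/s$ shows that $\mathcal P(\nu)$ is continuous in the positions of the atoms. So such types suffice for the supremum. ∎

## E The limit of many hidden units: upper bound

**Lemma 7.** *Let $G=\bigotimes_kG_k$ be a product of probability measures. Let $\phi_k$ be a bounded function of the $k$-th coordinate, all with values in one Hilbert space. For every scalar path $p$,*
$$\Gamma\Big(p;\sum_k\phi_k\Big)\le\sum_k\Gamma(p;\phi_k).$$

*Proof.* By projection we may assume that the space is finite-dimensional. Put $\delta_j=p_j-p_{j-1}$, with $p_{-1}=0$. For $t\in[0,1]^{J+1}$, give each unit its own field $h^k$, such that the level-$j$ increments of different units have correlation $t_j$. Let $\Gamma_t$ be the cascade free energy of
$$\mathcal H_t=\sum_k\Big(h^k_\tau\cdot\phi_k-\frac c2|\phi_k|^2\Big)-\frac{c(t)}2\sum_{k\ne k'}\phi_k\cdot\phi_{k'},\qquad c(t)=\sum_ju_jt_j\delta_j .$$
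At $t\equiv1$ this is the left side of the lemma. At $t\equiv0$ the recursion factorizes and gives the right side.

Let $\mathcal F_i$ be generated by the levels up to $i$, and let
$$\mathcal K_i=\sum_{k\ne k'}\operatorname{tr}\operatorname{Cov}_{\mathbb Q}(\phi_k,\phi_{k'}\mid\mathcal F_i).$$
Integration by parts and the two-replica formula of Section B give
$$\partial_{t_j}\Gamma_t=\frac{\delta_j}2\sum_{i\ge j}(u_{i+1}-u_i)\,\mathbb E_{\mathbb Q}\mathcal K_i .$$
Lower $t_J$ to zero first, then $t_{J-1}$, and so on. It suffices to show that $\mathcal K_i\le0$ whenever $t_j=0$ for all $j>i$.

Condition on $\mathcal F_i$, and treat the configuration as level $J+1$. By the Gibbs variational principle, applied level by level, $\mathbb Q(\cdot\mid\mathcal F_i)$ maximizes
$$\mathbb E_{\mathbb Q'}\mathcal H_t-\sum_{j=i+1}^{J+1}b_j\,\mathrm{KL}_j(\mathbb Q')$$
over laws $\mathbb Q'$, where $b_{J+1}=1$. Here $\mathrm{KL}_j$ is the relative entropy of the joint law of levels $i+1,\dots,j$. All the weights $b_j$ are positive, and the reference law is a product over units.

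Replace the maximizer by the product of its marginals on the units. No $\mathrm{KL}_j$ increases, and the one-unit terms of $\mathcal H_t$ keep their means. The interaction term increases by $\frac12c(t)\mathcal K_i$. Maximality therefore forces $c(t)\mathcal K_i\le0$. If $c(t)=0$, the conditional law is already a product and $\mathcal K_i=0$. ∎

**Proof of Theorem 1, parts 1 and 2.** Under (H) we have $g\ge0$, and $\sum_{k'}g(r,1,w\cdot w^\star_{k'})\le g(r,1,|W^\star w|)$. Dropping the linear part and the off-diagonal terms of $\mathcal C(W,W)$ gives
$$\epsilon_g(W)\ge\mathcal E_{\nu_W}.\tag{8}$$
Let $c_*=\alpha\beta/\big(2+2\beta\max_rg(r,r,r^2)\big)$ and
$$\mathcal Q(W)=\mathcal P(\nu_W)-c_*\big(\epsilon_g(W)-\mathcal E_{\nu_W}\big).$$
We claim that, for every $z$,
$$n^{-1}\mathbb E\log\mathcal Z(\{\mathcal Q\le z\})\le z+o(1).\tag{9}$$
By (8), $\mathcal Q\le\Phi$, so $z=\Phi$ gives the upper bound in part 1. Taking $z=\Phi-\min(1,c_*)\eta$ and using concentration gives part 2. It remains to prove (9).

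*Step 1: reduction to one cell.* In the covariance $\rho$, round $l(W)$ to a net of mesh $1/K$. By Lemma 2(b) this changes the free entropy by $O(1/K)$, and (8) remains true. Partition the students by the net point and, to precision $1/N$, by $\rho(W,W)$, $W^\star w_k$ and $s_k=|(w_k)_\perp|^2$. There are at most $(CK)^NN^{O_K(1)}$ cells. By (3), keeping only the best cell costs $O(\sqrt{\log K/K})$.

Pass to a subsequence in $N$ along which these labels converge. If some $s_k$ tends to zero, the cell is negligible. Otherwise we obtain types $\theta_k$ with law $\nu$, and a limit $A\ge\mathcal E_\nu$ of $\rho(W,W)$.

The cell lies in a product of one-unit shells of total volume $\exp(\frac N2\sum_k(1+\log s_k)+o(N))$. Let $G_n$ be the normalized product measure on these shells, restricted to the cell. We may assume that its mass is at least $e^{-Cn}$, since otherwise there is nothing to prove. Under the product measure, the directions $U_k$ of the $(w_k)_\perp$ are independent and uniform.

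*Step 2: the overlap.* Add one feature of size $o(1)$ to the residual so that its variance is constant on the cell. Let $R$ be the resulting correlation, with feature map $\phi$. Let $\phi_k(U_k)$ be the feature vector, for the kernel $g$, of the unit with the limiting labels and direction $U_k$. Then
$$\tfrac12|\phi_k-\phi_k'|^2=\gamma_{\theta_k}\big(s_k(1-U_k\cdot U_k')\big),\qquad A(1-R)=\frac1{2K}\Big|\sum_k(\phi_k-\phi_k')\Big|^2+o(1).$$
Use (4), then enlarge the cell to the product of shells, then apply Lemma 7. This gives
$$\Gamma(p;\sqrt n\phi)\le\sum_k\Gamma(p/A;\sqrt N\phi_k)+o(n)\int p.$$

*Step 3: one unit.* Fix paths $v_k\le s_k$, depending only on the type, on a common grid. Write $\gamma_k=\gamma_{\theta_k}$. Under (H), $\gamma_k$ is concave on $[0,2s_k]$ and nondecreasing on $[0,s_k]$. Thus $p'=(p/A)\,s_k\gamma_k'(v_k)$ is a nonnegative, nondecreasing path.

As in Guerra's bound, compare with $\Gamma(p';\sqrt NU_k)$ using (4), and bound $\gamma_k$ by its tangent at $v_k(u)$. Then apply Lemma 3 with $d=1$. The terms containing $\gamma_k'$ cancel, leaving
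$$\Gamma(p/A;\sqrt N\phi_k)\le N\Big[S(1,v_k/s_k)+\frac1{2A}\int p\,\gamma_k(v_k)\Big]+o(N)\Big(1+\int p\Big).$$

*Step 4: conclusion.* Put $\bar v=K^{-1}\sum_k\gamma_k(v_k)$, so that $\bar v\le\mathcal E_\nu\le A$. Steps 2 and 3 verify the hypothesis of Lemma 4 with $d=1$, $\xi(R)=AR$, $\zeta=0$, $\kappa=\alpha$ and the path $\bar v/A$. Restoring the volume and the weight decay, the free entropy of the cell is at most
$$\frac1K\sum_k\Big[S(s_k,v_k)+\frac{1-\beta\lambda r_k^2}2\Big]+\alpha V(A,\bar v).$$
The definition of $V$ gives $\alpha V(A,\bar v)\le\alpha V(\mathcal E_\nu,\bar v)-c_*(A-\mathcal E_\nu)$. Optimizing the paths yields $\mathcal P(\nu)-c_*(A-\mathcal E_\nu)$. By continuity this is at most $z+O(1/K)$, which proves (9). ∎

## F The zero temperature limit

**Proof of Theorem 1, part 3.** We return to the network itself. The normalized volume of $\mathcal W$ is at most $e^{Cn}$, so $\beta\min\mathcal L\le Cn-\log\mathcal Z(\mathcal W)$. Hence $n^{-1}\mathbb E\min\mathcal L$ is asymptotically at most $\liminf_\beta(-\Phi/\beta)$.

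For the converse we need a modulus of continuity that is uniform in $K$. Let
$$\omega_\varepsilon=\mathbb E\sup\frac1P\sum_\mu|f_W-f_{W'}|(x^\mu),$$
where the supremum is over pairs in $\mathcal W$, with $L+1$ in place of $L$, such that $\|W-W'\|_{\rm op}\le C\varepsilon$. By Lemma 1, the population mean of each term is $O(\sqrt\varepsilon)$.

Let $\bar\sigma_w$ be the centred output of one unit, and let $\varsigma_\mu$ be random signs. Symmetrization and contraction bound the fluctuation by
$$\frac{4\sqrt K}P\,\mathbb E\sup_{|w-w'|\le C\varepsilon}\sum_\mu\varsigma_\mu(\bar\sigma_w-\bar\sigma_{w'})(x^\mu)\le C\frac{\sqrt{KNP}}P\,\varepsilon\sqrt{\log(1/\varepsilon)}.$$
The last inequality is Dudley's bound on a ball of $\mathbb R^N$. Thus $\omega_\varepsilon=O(\sqrt\varepsilon)$.

Take a minimizer. Rescale its rows by factors $1+O(\varepsilon)$ so that their norms lie in $[r_-+\varepsilon,r_+-\varepsilon]$, and add any matrix of operator norm at most $\varepsilon$. The resulting set has normalized volume at least $(\varepsilon/C)^n$, and it lies in $\mathcal W$ with $L+1$ in place of $L$.

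The loss truncated at level $M$ is $\sqrt{2M}$-Lipschitz and smaller than the square loss. Its partition function therefore satisfies
$$\mathbb E\log\mathcal Z_M\ge-\beta\,\mathbb E\min\mathcal L-Cn\beta\sqrt{M\varepsilon}-n\log(C/\varepsilon).$$
By Lemma 2(a), $\mathbb E\log\mathcal Z_M\le\mathbb E\log\mathcal Z+n\beta\,o_M(1)$. Recall that $\Phi$ does not depend on $L$. Take the limit in $N$ and $K$, then let $\beta\to\infty$, $\varepsilon\to0$ and $M\to\infty$, in this order. This gives the matching bound $\limsup_\beta(-\Phi/\beta)$. ∎

**Proof of Corollary 2.** On the compact set of all laws on the closure of the set of types, define
$$E^{\rm RS}(\nu)=\tfrac12(\mathsf r_\nu)_+^2+\tfrac\lambda2\int r^2d\nu,\qquad \mathsf r_\nu=\sqrt{\alpha\mathcal E_\nu}-\tfrac12\int\sqrt s\,d\nu .$$

*Minimizers have one atom.* Let $\nu$ be a minimizer. Then $\mathcal E_\nu>0$, since otherwise $\nu=\delta_{(1,1)}$ and decreasing $r$ lowers the value. By the first-order condition, $\nu$ is supported on the minimizers of
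$$A'e_\theta-B'\sqrt s+\tfrac\lambda2r^2,$$
where $A'$ and $B'$ are positive multiples of $(\mathsf r_\nu)_+$. If $\mathsf r_\nu\le0$, all the mass is at $r=r_-$. But then $\mathcal E_\nu\ge g_1(1)(1-r_-)^2$, and the condition on $r_-$ gives $\mathsf r_\nu>0$. So $A',B'>0$.

Write $m=r\sin\varphi$. The angle must maximize $2A'g_1(\sin\varphi)+B'\cos\varphi$, whose derivative is $\sin\varphi\,(A'\varphi\cot\varphi/\pi-B')$. Since $\varphi\cot\varphi$ decreases strictly to zero on $(0,\pi/2]$, the maximizer is unique and smaller than $\pi/2$. The remaining function of $r$ is strictly convex. So $\nu$ is a single atom with $s>0$, and $\min_\nu E^{\rm RS}(\nu)=E^{\rm RS}$.

*Test paths.* Let $T=1/\beta$ and $\chi>0$, and let $\varepsilon\ge0$ be small depending on $\chi$. In (1), use
$$v_\theta(u)=T(\chi\sqrt s-\varepsilon s)+\varepsilon s\,\mathbf 1\{u<T\}.$$
If this exceeds $s$, which requires $s=O(T^2)$, use $v_\theta\equiv s$ instead. Insert these paths in the two-step formula for $S$ and use $\gamma_\theta'(0)=g_1'(1)=\frac14$. Uniformly in $\nu$, we obtain $-\mathcal P(\nu)/\beta\ge E_{\chi,\varepsilon}(\nu)-o(1)$, where
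$$E_{\chi,\varepsilon}(\nu)=\frac{\alpha\mathcal E_\nu/2}{1+\int\big[\tfrac14\chi\sqrt s-\tfrac14\varepsilon s+\gamma_\theta(\varepsilon s)\big]d\nu}-\frac1{2\chi}\int\sqrt s\,d\nu-C_\chi\varepsilon^2+\frac\lambda2\int r^2d\nu .$$
This function is continuous in $\nu$, and $\sup_\chi E_{\chi,0}(\nu)=E^{\rm RS}(\nu)$.

If $\nu$ is not a minimizer, then $E_{\chi,0}(\nu)>E^{\rm RS}$ for some $\chi$. If it is a minimizer, the supremum is attained at some $\chi\in(0,\infty)$. Since $g_1''(t)=1/(2\pi\sqrt{1-t^2})$, the difference $\frac14\varepsilon s-\gamma_\theta(\varepsilon s)$ is at least a positive constant times $\varepsilon^{3/2}$. Hence $E_{\chi,\varepsilon}(\nu)>E^{\rm RS}$ for small $\varepsilon>0$.

The open sets $\{E_{\chi,\varepsilon}>E^{\rm RS}\}$ therefore cover the compact set of laws. Over a finite subcover, the maximum of the functions $E_{\chi,\varepsilon}$ exceeds $E^{\rm RS}$ by a uniform positive amount. Therefore $E>E^{\rm RS}$. ∎
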